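\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\pab}{\bar\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\ja}[1]{\langle #1\rangle}
\newcommand{\ho}{\hat\omega}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Global stability of Minkowski space\\ in the moving puncture gauge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moving puncture gauge of numerical relativity, which consists of the $1+\log$ slicing and the damped Gamma-driver shift, defines a global system of coordinates on the future development of small asymptotically flat vacuum data. No symmetry is assumed. In particular the BSSN equations have global smooth solutions for such data. The result is part of a complete classification. A Bona--Mass\'o slicing with gauge function $f$, coupled to a Gamma-driver with damping $\eta\ge0$, is stable in the large exactly when $f'(1)+2f(1)=2$ and $\eta>0$. In all other cases arbitrarily small data lead to a gauge shock. Among the slicings $f=N/\alpha$ this singles out the value $N=2$ used in practice.
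\end{abstract}

\section{Introduction}

The subject of this paper is the global Cauchy problem for the Einstein vacuum equations $R_{\mu\nu}=0$ in the gauge on which much of numerical relativity is based. In coordinates $(T,y)$ write the metric as
$$
g=-\alpha^2dT^2+\gamma_{ij}(dy^i+\beta^idT)(dy^j+\beta^jdT).
$$
Let $n$ be the future unit normal to the slices and $K_{ij}$ their second fundamental form, with trace $K=-\nabla_\mu n^\mu$. Put
$$
D=\alpha n=\pa_T-\beta^j\pa_{y^j},\qquad
\tilde\gamma_{ij}=(\det\gamma)^{-1/3}\gamma_{ij},\qquad
\tilde\Gamma^i=-\pa_{y^j}\tilde\gamma^{ij}.
$$
We fix the coordinates by the evolution equations
\begin{align}
D\alpha&=-\alpha^2f(\alpha)K,\label{BM}\\
D\beta^i&=\mu_0\tilde\Gamma^i-\eta\beta^i,\label{GD}
\end{align}
where $f$ is smooth and positive near $\alpha=1$, and $\mu_0>0$, $\eta\ge0$ are constants. The first equation is the Bona--Mass\'o slicing condition \cite{BM}. The second is the Gamma-driver of \cite{ABD}, in the form given in \cite[(26)]{vM}. The choice
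$$
f(\alpha)=2/\alpha,\qquad \mu_0=3/4,\qquad \eta>0
$$
is the \emph{moving puncture gauge}, and its first half is called $1+\log$ slicing. Gauges of this type, combined with the BSSN form of the Einstein equations \cite{SN,BS}, made possible the black hole simulations \cite{CLMZ,BCC} and have been standard since then.

The rigorous theory of these gauges has been local in time. Strong hyperbolicity and local well-posedness were studied by Beyer and Sarbach \cite{BeS} and by Gundlach and Mart\'in-Garc\'ia \cite{GM}. There is also a concrete reason to doubt that the coordinates last. Alcubierre \cite{Al1,Al2} discovered that the characteristics of \eqref{BM} may cross in a perfectly regular space-time, producing a \emph{gauge shock}. He showed that the slicing equation is linearly degenerate only if
\begin{equation}\label{Alc}
\alpha f'(\alpha)+2f(\alpha)=2,
\end{equation}
that is, only if $f=1+k/\alpha^2$. The $1+\log$ slicing is not of this form, and gauge shocks do occur in strong field computations with it, see \cite{GGH,BH}. Alcubierre also observed that $f=2/\alpha$ satisfies \eqref{Alc} at the single point $\alpha=1$, and connected this with its empirical robustness. The question of how the standard gauge avoids shocks in practice was raised again by Brown \cite{Br}. To our knowledge it has not been decided whether the gauge exists for all time on even a small open set of gravitational waves.

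For other gauges the answer is known. Stability of Minkowski space was proved by Christodoulou and Klainerman \cite{CK} with a maximal foliation, and by Lindblad and Rodnianski \cite{LR1,LR2} in wave coordinates. Later proofs use generalized wave coordinates \cite{HV} and the Newman--Unti gauge \cite{LOW}. The asymptotic system of a harmonic scheme of numerical relativity was analyzed in \cite{GH}. These results do not settle the question for \eqref{BM}--\eqref{GD}, since the change of coordinates is itself the solution of a nonlinear hyperbolic problem, with its own characteristic cones.

In this paper we determine all $f,\mu_0,\eta$ for which the gauge is stable in the large. They are those with
\begin{equation}\label{cond}
f'(1)+2f(1)=2,\qquad \eta>0.
\end{equation}
The first condition turns out to be the null condition of Klainerman \cite{K} and Christodoulou \cite{C1} for the equation of the time function. On exact Minkowski space, and for compactly supported perturbations of the lapse, their theorems therefore give a global foliation. The difficulty is to pass to a space-time which has mass and emits radiation. The gravitational waves then enter the equation both as a source and as coefficients which decay too slowly for the usual energy estimate. They travel along the light cone, while the lapse propagates with the speed $\sqrt{f(1)}$. Equations with the null condition have been treated on various curved backgrounds, see \cite{WY,Y}, but we know of no result covering this situation.

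Our results concern small data which satisfy the constraints. They say nothing about black holes, about constraint violations, or about the variants of \eqref{GD} without advection terms.

\section{The main theorems and the strategy of their proof}

Let $\R^{1+3}_+=\{(t,x):t\ge0\}$, $r=|x|$, $\rho=1+t+r$, and let $m$ be the Minkowski metric. We write $Z^I$ for a product of $|I|$ of the fields $\pa_\mu$, $x_\mu\pa_\nu-x_\nu\pa_\mu$, $x^\mu\pa_\mu$. We consider smooth metrics $g=m+h$ on $\R^{1+3}_+$ such that
\begin{equation}\label{hyp}
|Z^Ih|\le\ve\rho^{-1+\delta}\quad\text{for }|I|\le15,\qquad
\pa_\mu\big(\sqrt{|g|}\,g^{\mu\nu}\big)=0.
\end{equation}
The second requirement, the wave coordinate condition, is needed only if $f(1)=1$.

\begin{theorem}\label{main}
Assume \eqref{cond}. Let $0<\sigma\le1/12$ and $\delta=\sigma/100$. There are $\ve_0>0$ and $C$ such that the following holds for $\ve\le\ve_0$. Let $g$ satisfy \eqref{hyp}, and let $\alpha_0,\beta_0$ be smooth on $\R^3$ with
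\begin{equation}\label{gdata}
|\nabla^k(\alpha_0-1)|\le\ve\ja r^{-1+\delta-k}\quad(k\le15),\qquad
|\nabla^k\beta_0|\le\ve\quad(k\le4).
\end{equation}
Then there is a unique smooth diffeomorphism $(t,x)\mapsto(T,y)$ of $\R^{1+3}_+$, equal to the identity on $t=0$, such that the level sets of $T$ are space-like and the lapse and shift solve \eqref{BM}, \eqref{GD} with initial values $\alpha_0,\beta_0$. In the coordinates $(T,y)$,
\begin{align}
|\alpha-1|+|\beta^i|+|K_{ij}|+|\tilde\Gamma^i|&\le C\ve(1+T)^{-1+2\sigma},\label{dec1}\\
|\gamma_{ij}-\delta_{ij}|&\le C\ve(1+T)^{-1/2+2\sigma}.\label{dec2}
\end{align}
\end{theorem}

To apply this to the Einstein equations we recall the theorem of Lindblad and Rodnianski \cite[Theorem 1.1]{LR2}. Fix $0<a<1$ and a smooth function $\chi_0(r)$ equal to $0$ for $r\le1/2$ and to $1$ for $r\ge3/4$. Let $(\R^3,\gamma_0,k_0)$ be smooth data satisfying the vacuum constraints, with $\gamma_{0ij}=(1+\chi_0M/r)\delta_{ij}+h^1_{ij}$, $h^1=o(r^{-1-a})$, $k_0=o(r^{-2-a})$ and
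\begin{equation}\label{vac}
M+\sum_{k\le20}\big\|(1+r)^{1/2+a+k}(\nabla^{k+1}h^1,\nabla^kk_0)\big\|_{L^2}\le\ve.
\end{equation}
If $\ve$ is small, the data have a future causally geodesically complete development $g=m+h$ on $\R^{1+3}_+$, in wave coordinates, and $|Z^Ih|\le C\ve\rho^{-1+C\ve}$ for $|I|\le15$. For small $\ve$ this is \eqref{hyp}, with $C\ve$ in place of $\ve$. The BSSN equations are satisfied by the $3+1$ variables of any vacuum metric. We therefore obtain the following.

\begin{cor}\label{bssn}
Assume \eqref{cond}, as is the case for the moving puncture gauge. For all vacuum data as in \eqref{vac} and gauge data as in \eqref{gdata}, with $\ve$ sufficiently small, the BSSN equations coupled to \eqref{BM}, \eqref{GD} have a smooth solution on $[0,\infty)\times\R^3$. It obeys \eqref{dec1}, \eqref{dec2} and defines a future causally geodesically complete vacuum space-time.
\end{cor}

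\begin{remark}
Condition \eqref{gdata} admits $\alpha_0=1$, as well as lapses with a $1/r$ tail unrelated to the mass. Theorem \ref{main} uses no field equations. It applies, for instance, to the Einstein-scalar field solutions of \cite{LR2}.
\end{remark}

Neither part of \eqref{cond} can be dropped.

\begin{theorem}\label{shock}
Let $g=m$.
\begin{enumerate}
\item If $f'(1)+2f(1)\ne2$, there is a radial $\varphi\in C_0^\infty(\R^3)$ such that, for all small $\ve>0$, the spherically symmetric foliation solving \eqref{BM} with $\alpha_0=(1+\ve\varphi)^{-1}$ does not extend smoothly to $\R^{1+3}_+$.
\item If $\eta=0$, there is a radial $\varphi\in C_0^\infty(\R^3\setminus0)$ such that, for all small $\ve>0$, the spherically symmetric coordinates solving \eqref{GD} with $T=t$ and $\beta_0=\ve\varphi\,x/r$ do not extend smoothly to $\R^{1+3}_+$.
\end{enumerate}
\end{theorem}

A unique solution with symmetric data is symmetric. Thus the conclusion of Theorem \ref{main} holds if and only if \eqref{cond} does. Theorem \ref{shock} is the easier half. Its proof follows the radial argument of John \cite{J}, see also \cite{Ho}, and its first part is an instance of the shock formation studied without symmetry in \cite{C2,Sp}.

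We now describe the proof of Theorem \ref{main}. Constants implicit in $\les$ may depend on $f,\mu_0,\eta,\sigma$, but not on $\ve$.

{\bf The linear part.} Equation \eqref{BM} does not involve the spatial coordinates. It is a quasilinear wave equation for $T=t+\phi$ with speed $c=\sqrt{f(1)}$ and with a source of the size of $\pa h$. The function $\phi$ need not have finite energy. We write $\phi=\psi+u$, where $\psi$ solves the flat linear equation with the given source and data. The source is concentrated at $r=t$, which for $c\neq1$ is not characteristic. Integration along characteristics, in the manner of \cite{L1,LR1}, then gives $|\pa\psi|\les\ve\rho^{-1+4\delta}$.

{\bf The energy estimate.} The remainder $u$ has finite energy. Its equation has coefficients whose derivatives are only $O(\ve t^{-1+\delta})$ near $r=t$, so the multiplier $\pa_t$ would allow growth like $\exp(t^\delta)$. The main observation is that for $c>1$ the generator $\pa_t+\pa_r$ of the light cone is \emph{time-like} for the gauge waves. It can serve as a multiplier, it does not see the oscillations of $h$, and its deformation has a good sign by the identity of Morawetz \cite{Mo}. For $c<1$ the light cone is space-like for the gauge waves, and a monotone weight is enough. Near $r=ct$ we use the ghost weight of Alinhac \cite{A}, made to move slightly faster than the cone so as to absorb the long range terms.

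{\bf The commutators.} With two speeds the boosts are not available, and we use the inequalities of Klainerman and Sideris \cite{KS}. The interactions of $u$ with itself gain decay from the null condition. Its interactions with $h$ and $\psi$ do not, but they are triangular with respect to the number of vector fields, as in \cite{LR1,L2}. Each step of the resulting induction costs a factor $t^{4\delta}$.

{\bf The shift.} Once $T$ is known, \eqref{GD} becomes a damped quasilinear elastic wave equation for $y$. Its source decays too slowly for global $L^2$ methods. We combine heat kernel type bounds in $L^\infty$ for low frequencies, compare \cite{Ma}, with uniformly local energy estimates. The diffusion accounts for the exponent $1/2$ in \eqref{dec2}.

\section{The gauge conditions as wave equations}\label{sec:eq}

\subsection{The slicing}
For a time function $T=t+\phi$ we have $\alpha=(-g^{\mu\nu}\pa_\mu T\pa_\nu T)^{-1/2}$ and $n^\mu=-\alpha g^{\mu\nu}\pa_\nu T$. Define $W(\alpha)$ by $W(1)=1$ and $\alpha W'/W=1-1/f$. Then
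$$
\nabla_\mu(W\nabla^\mu T)=-\nabla_\mu\Big(\frac W\alpha n^\mu\Big)=\frac W\alpha\Big(K+\frac{n(\alpha)}{\alpha f}\Big).
$$
Hence \eqref{BM} is equivalent to
\begin{equation}\label{fol}
\pa_\mu\mathcal F^\mu(h,\pa\phi)=0,\qquad
\mathcal F^\mu(h,p)=\sqrt{|g|}\,W(\alpha)\,g^{\mu\nu}(\delta^0_\nu+p_\nu).
\end{equation}
This is the foliation equation of \cite{Al2} in divergence form. The data are $\phi=0$ and $\pa_t\phi=\phi_1:=\alpha_0^{-1}(-g^{00})^{-1/2}-1$ at $t=0$. Since $\pa\alpha/\pa p_\nu=\alpha^3\nabla^\nu T$,
\begin{equation}\label{G}
G^{\mu\nu}:=\frac{\pa\mathcal F^\mu}{\pa p_\nu}=\sqrt{|g|}\,W\Big(g^{\mu\nu}+\big(1-\frac1f\big)n^\mu n^\nu\Big).
\end{equation}
This tensor is symmetric. Its Taylor expansion is
$$
G^{\mu\nu}=m_c^{\mu\nu}+A_0^{\mu\nu}(h)+B^{\lambda\mu\nu}p_\lambda+O(|h|^2+|p|^2),
$$
where $m_c=\operatorname{diag}(-c^{-2},1,1,1)$, $c^2=f(1)$, and $A_0$ is linear. The constant tensor $B$ is totally symmetric and invariant under rotations. We put $\Box_c=m_c^{\mu\nu}\pa_\mu\pa_\nu$, $\omega=x/r$ and $\ho=(-c,\omega)$.

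\begin{lemma}\label{null}
We have $B^{\lambda\mu\nu}\ho_\lambda\ho_\mu\ho_\nu=c^{-1}\big(f'(1)+2f(1)-2\big)$.
\end{lemma}
\begin{proof}
Take $h=0$ and $p=s\ho$. Up to $O(s^2)$ we have $\alpha=1+cs$ and $n^\mu\ho_\mu=-c-s$, so
$$
W^{-1}G^{\mu\nu}\ho_\mu\ho_\nu=1-c^2+\big(1-1/f(1+cs)\big)(c+s)^2+O(s^2).
$$
The right side vanishes at $s=0$, and its derivative there is the stated number.
\end{proof}

Until Section \ref{sec:shock} we assume \eqref{cond}. Write
$$
\mathcal F^\mu(h,p)=\mathcal F^\mu(0,0)+m_c^{\mu\nu}p_\nu+\ell^\mu(h)+\cN_2^\mu(h,p)+\cN_3^\mu(h,p),
$$
where $\ell$ is linear, $\cN_2$ is quadratic and $\cN_3$ vanishes to third order.

If $c=1$ then $f'(1)=0$, so $W-1$ and $1-1/f$ vanish to second order at $\alpha=1$. In this case we subtract from $\mathcal F^\mu$ the divergence free field $\sqrt{|g|}g^{\mu0}$. This changes neither the equation nor $G$, and it makes $\ell=0$. Moreover $A_0$ is then the linear part of $\sqrt{|g|}g^{\mu\nu}$, so the wave coordinate condition gives $|\pa_\mu A_0^{\mu\nu}|\les|h||\pa h|$.

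Let $\Gamma$ denote any of the fields $\pa_\mu$, $\Omega_{ij}=x^i\pa_j-x^j\pa_i$, $S=t\pa_t+r\pa_r$. Recall that $\ja{r-t}^k|\pa^kv|\les\sum_{|I|\le k}|Z^Iv|$. The only properties of $h$ and $\phi_1$ that we need to solve \eqref{fol} are
\begin{gather}
\ja{r-t}^k|\pa^k\Gamma^Ih|\les\ve\rho^{-1+\delta},\qquad
|\nabla^k\phi_1|\les\ve\ja r^{-1+\delta-k},\qquad k+|I|\le15,\label{h1}\\
\ell=0\quad\text{and}\quad|\pa_\mu A_0^{\mu\nu}(h)|\les\ve\rho^{-2+2\delta}\qquad\text{if }c=1.\label{h2}
\end{gather}
These bounds persist, uniformly in $R\ge1$, if $h$ and $\phi_1$ are multiplied by a cutoff $\chi(\sqrt{t^2+r^2}/R)$ with $\chi=1$ near $0$. By finite speed of propagation, the small solutions of the truncated problems agree on any compact set once $R$ is large. We may therefore assume that all functions in Sections \ref{sec:vf}--\ref{sec:fol} have compact support in $x$ on bounded time intervals. No constant will depend on the support.

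\subsection{The shift}
Suppose $T$ has been found. In the coordinates $(T,x)$ the metric has lapse $\alpha$, a shift $\bar\beta$ and a spatial part $\bar\gamma_{ab}$, and $D=\pa_T-\bar\beta^a\pa_a$. For new spatial coordinates $y=x+\xi$ the shift is $\beta=-Dy=\bar\beta-D\xi$. Let
$$
e=(\nabla y)^{-1},\qquad \gamma_{ij}=\bar\gamma_{ab}e^a_ie^b_j,\qquad
\Theta=(\det\gamma)^{-1/2}=\det\nabla y/\sqrt{\det\bar\gamma}.
$$
We have $\tilde\gamma^{ij}=\Theta^{-2/3}\gamma^{ij}$ and $\Delta_{\bar\gamma}y^i=\Theta\,\pa_{y^j}(\Theta^{-1}\gamma^{ij})$. Hence \eqref{GD} reads
\begin{equation}\label{yeq}
D^2y^i+\eta Dy^i=-\mu_0\tilde\Gamma^i=\mu_0\Theta^{-2/3}\Big(\Delta_{\bar\gamma}y^i+\frac13\gamma^{ij}e^a_j\pa_a\log\Theta\Big).
\end{equation}
Since $\pa_a\log\det\nabla y=e^b_k\pa_a\pa_b\xi^k$, this is
\begin{equation}\label{xieq}
D^2\xi+\eta D\xi=\tilde\gamma^{-1}L^{ab}\pa_a\pa_b\xi+F,\qquad
L^{ab}_{jk}=\mu_0\Big(\gamma_{jk}\bar\gamma^{ab}+\frac13e^a_je^b_k\Big),
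\end{equation}
where $F=D\bar\beta+\eta\bar\beta+\Psi(\bar\gamma,\nabla\xi)\nabla\bar\gamma$ with $\Psi$ smooth. Note that $L^{ab}_{jk}=L^{ba}_{kj}$ and that $L^{ab}_{jk}\pa_au^j\pa_bu^k$ is positive definite in $\nabla u$. Thus \eqref{xieq} is a symmetric hyperbolic system for $(\nabla\xi,D\xi)$.

\section{Vector fields and weighted inequalities}\label{sec:vf}

We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $|\pa\Gamma^{\le1}v|=\sum_{|I|\le1}|\pa\Gamma^Iv|$. We have $\Box_c\Gamma=\hat\Gamma\Box_c$, where $\hat S=S+2$ and $\hat\Gamma=\Gamma$ for the other fields. Define
$$
q=\min(\ja{r-ct},1+t),\qquad d=\min(\ja r,\ja{r-t},q).
$$
Then $\rho\les\ja r+q$ and $\rho d\les\ja rq$. Let $\vartheta=\frac13\min(1,c,|c-1|)$ if $c\ne1$, and $\vartheta=\frac13$ if $c=1$. The \emph{gauge zone} and the \emph{light zone} are
$$
\cK=\{t\ge1,\ |r-ct|\le\vartheta t\},\qquad \cK'=\{t\ge1,\ |r-t|\le\vartheta t\}.
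$$
They are disjoint unless $c=1$, when they coincide. In $\cK$ we have $r\sim t\sim\rho$ and $d\sim q\sim\ja{r-ct}$. Outside $\cK$ we have $q\sim1+t$.

The derivatives tangent to the gauge cones are $\pab_\mu=\pa_\mu+c^{-1}\ho_\mu\pa_t$. The identity $r(\pa_r+c^{-1}\pa_t)=S+(r/c-t)\pa_t$ gives
\begin{equation}\label{tan}
t|\pab v|\les\sum_{|I|=1}|\Gamma^Iv|+q|\pa v|\qquad\text{in }\cK.
\end{equation}
The next lemma is a form of the inequalities of \cite{KS}.

\begin{lemma}\label{KSl}
For smooth $v$ with compact support in $x$,
\begin{align}
q\big(|\pa\pa_tv|+|\Delta v|\big)&\les|\pa\Gamma^{\le1}v|+(1+t)|\Box_cv|,\label{KS1}\\
|\nabla^2v|&\les|\Delta v|+\ja r^{-1}|\pa\Gamma^{\le1}v|,\label{KS2}\\
\|q\pa^2v\|&\les\|\pa\Gamma^{\le1}v\|+(1+t)\|\Box_cv\|.\label{KS3}
\end{align}
\end{lemma}
\begin{proof}
By rescaling we may take $c=1$. We compute modulo $O(|\pa\Gamma^{\le1}v|)$. Then $r\Delta v\equiv rv_{rr}$, and $r$ times an angular derivative of $\pa v$ is $\equiv0$. This gives \eqref{KS2}. Differentiating $Sv$ we find $tv_{tt}+rv_{tr}\equiv0$ and $tv_{tr}+r\Delta v\equiv0$, and also that $t$ times an angular derivative of $v_t$ is $\equiv0$. Since $v_{tt}=\Delta v-\Box_1v$, we get
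$$
(t\pm r)(\Delta v\pm v_{tr})\equiv t\,\Box_1v,
$$
and \eqref{KS1} follows. Finally $|\nabla q|\le1$, so integration by parts gives $\|q\nabla^2v\|\les\|q\Delta v\|+\|\nabla v\|$. This proves \eqref{KS3}.
\end{proof}

For a function $u$ we define
$$
E=\sum_{|I|\le10}\|\pa\Gamma^Iu\|,\qquad
\cX=E+\sum_{|I|\le9}\|q\pa^2\Gamma^Iu\|.
$$

\begin{lemma}\label{sob}
Let $v=\Gamma^Iu$. Then
\begin{align}
\|r^{-1}q\,\pa v\|+\sup_r r^{1/2}\|\Gamma v(t,r\,\cdot)\|_{L^2(S^2)}&\les\cX,\qquad|I|\le9,\label{S1}\\
\rho|\pa v|+\ja rq|\pa^2v|+r^{1/2}|\Gamma v|&\les\cX,\qquad|I|\le6.\label{S2}
\end{align}
\end{lemma}
\begin{proof}
Integration from infinity along rays gives, for any $\varphi$,
$$
r\|\varphi(r\,\cdot)\|^2_{L^2(S^2)}\le\|\pa_r\varphi\|^2,\qquad
r^2\|\varphi(r\,\cdot)\|^2_{L^2(S^2)}\le2\|\varphi\|\|\pa_r\varphi\|.
$$
For $|I|\le9$ we have $\|\nabla(q\pa v)\|\les\cX$. Hardy's inequality and the first formula give \eqref{S1}. We also get $\|q\pa v\|_{L^6}\les\cX$. For $|I|\le6$ the embedding $W^{1,6}\subset L^\infty$ then yields $q|\pa v|\les\cX$. Next apply the first formula to $\Gamma v$, and the second to $\pa v$ and $q\pa^2v$, together with $H^2(S^2)\subset L^\infty$. For $r\le1$ use the ordinary Sobolev inequality instead of the second formula. This bounds $r^{1/2}|\Gamma v|$, $\ja r|\pa v|$ and $\ja rq|\pa^2v|$. Since $\rho\les\ja r+q$, \eqref{S2} follows.
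\end{proof}

\section{Decay estimates for the linear part}

Let $\psi$ be the solution of
$$
\Box_c\psi=-\pa_\mu\ell^\mu(h),\qquad(\psi,\pa_t\psi)|_{t=0}=(0,\phi_1),
$$
and put $U=(h,\pa\psi)$.

\begin{prop}\label{lin}
For $|I|\le10$ we have $|\Gamma^IU|+d\,|\pa\Gamma^IU|\les\ve\rho^{-1+4\delta}$.
\end{prop}
\begin{proof}
For $h$ this follows from \eqref{h1}. Let $v=\Gamma^I\psi$ with $|I|\le14$. Then
\begin{equation}\label{src}
|\Box_cv|\les\ve\rho^{-1+\delta}\ja{r-t}^{-1},\qquad\text{and}\qquad\Box_cv=0\ \text{ if }c=1.
\end{equation}
At $t=0$ the equation gives $|\pa^k\psi|\les\ve\ja r^{\delta-k}$ for $k\le15$, so $|v|+\ja r|\pa v|\les\ve\ja r^\delta$ there.

\emph{Step 1: $|v|\les\ve\rho^{2\delta}$ for $|I|\le14$.} The average of $1/|x|$ over a sphere of radius $ct$ is at most $1/(ct)$. So the data contribute $O(\ve\rho^\delta)$ to Kirchhoff's formula. The fundamental solution is positive and the bound \eqref{src} is radial. Hence the source contributes at most
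$$
\frac{C\ve\rho^\delta}r\int_0^t\int_{|r-c(t-\tau)|}^{r+c(t-\tau)}\frac{ds\,d\tau}{\ja{s-\tau}}.
$$
On the domain of integration $s+c\tau$ lies in an interval of length $2r$, and $|s-\tau|\les\rho$. In these two variables the integral is $O(r\log(1+\rho))$.

\emph{Step 2: $\ja r|\pa v|\les\ve\rho^{3\delta}$ for $|I|\le12$.} Fix $\omega\in S^2$. For $s\in\R$ the function $V(t,s)=s\,v(t,s\omega)$ satisfies
$$
(\pa_s^2-c^{-2}\pa_t^2)V=s\,\Box_cv-s^{-1}\sum_{i<j}\Omega_{ij}^2v.
$$
By Step 1, and since $|\Omega^2v|\les r|\pa\Omega v|$, the last term is $O(\ve\rho^{2\delta}\ja s^{-1})$. The first term is $O(\ve\rho^\delta\ja{|s|-t}^{-1})$, and it is absent if $c=1$. Integrate from $t=0$ along the lines $s\pm ct=\text{const}$. They are transversal to $s=0$, and for $c\ne1$ also to $|s|=t$. We obtain $|\pa V|\les\ve\rho^{2\delta}\log(1+\rho)$. Together with Step 1 this bounds $r\pa_tv$ and $r\pa_rv$. The angular derivatives and the region $r\le1$ are covered by Step 1.

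\emph{Step 3: $|\pa v|\les\ve\rho^{-1+4\delta}$ for $|I|\le11$.} By Step 2 we may assume $t\ge1$ and $|x|\le\vartheta t$. Let $\mathcal B$ be the ball with center $x$ and radius $\vartheta t$. In $\mathcal B$ we have $q\sim\ja{r-t}\sim t$, so \eqref{KS1}, \eqref{src} and Step 2 give $|\Delta v|\les\ve t^{-1+3\delta}\ja r^{-1}$. By Green's formula
$$
|\nabla v(t,x)|\les t^{-1}\sup_{\mathcal B}|v|+\int_{\mathcal B}\frac{|\Delta v(t,x')|}{|x-x'|^2}\,dx'\les\ve t^{-1+3\delta}\log(2+t).
$$
For the time derivative use $t\pa_tv=Sv-r\pa_rv$ and Steps 1 and 2.

\emph{Step 4.} Let $|I|\le10$. If $c\ne1$ then $\max(q,\ja{r-t})\gtrsim1+t$. So in all cases $(1+t)q^{-1}|\Box_cv|\les\ve\rho^{-1+\delta}d^{-1}$. Now \eqref{KS1}, \eqref{KS2} and Step 3 give $d|\pa^2v|\les\ve\rho^{-1+4\delta}$.
\end{proof}

\section{Energy estimates on a radiating background}

For a symmetric tensor $A$ we write $P_Av=\pa_\mu(A^{\mu\nu}\pa_\nu v)$.

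\begin{prop}\label{energy}
Let $G=m_c+H$ be symmetric, and suppose that for $0\le t\le t_*$
\begin{gather}
|H|+|SH|+d\,|\pa H|\le\epsilon\rho^{-1+\sigma},\label{H1}\\
|(\pa H^{\mu\nu})\ho_\mu\ho_\nu|\le\epsilon\rho^{-2+2\sigma}\qquad\text{in }\cK.\label{H2}
\end{gather}
If $\epsilon$ is sufficiently small, then for $t\le t_*$
$$
\|\pa v(t)\|\les\|\pa v(0)\|+\int_0^t\|P_Gv(\tau)\|\,d\tau.
$$
\end{prop}
\begin{proof}
Let $w(s)=\frac\pi2+\arctan s$, so that $w'=\ja s^{-2}$. Put
$$
w_1=w\big(r-ct-(1+t)^{1/4}\big),\qquad
w_2=\begin{cases}w(r-t),&c<1,\\0,&c\ge1,\end{cases}\qquad
a_0=\begin{cases}1,&c>1,\\2/c,&c\le1.\end{cases}
$$
We write $w_j'$ for $\pa_rw_j$. Our multiplier is $Xv+\kappa v$, where
$$
X=(a_0+w_1+w_2)\pa_t+Y,\qquad Y=\frac x{\ja r}\cdot\nabla,\qquad
\kappa=\kappa_0-\theta\ja r^{-5}.
$$
Here $\kappa_0=\frac12\operatorname{div}Y=\ja r^{-1}+\frac12\ja r^{-3}$, and $\theta>0$ is small depending on $c$. Let $\mathcal Q=G^{\mu\nu}\pa_\mu v\pa_\nu v$. Integration by parts gives
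\begin{equation}\label{ident}
\frac d{dt}\mathsf E_G+\int\mathsf B_G\,dx=\int\Big(\frac12(XH^{\mu\nu})\pa_\mu v\pa_\nu v-(P_Gv)(Xv+\kappa v)\Big)dx,
\end{equation}
where
\begin{align*}
\mathsf E_G&=\int\Big(\frac12X^0\mathcal Q-G^{0\nu}\pa_\nu v\,(Xv+\kappa v)\Big)dx,\\
\mathsf B_G&=G^{\mu\nu}\pa_\nu v\,(\pa_\mu X^\lambda\pa_\lambda v+v\,\pa_\mu\kappa)+\Big(\kappa-\frac12\pa_\mu X^\mu\Big)\mathcal Q.
\end{align*}

\emph{The energy is coercive.} With $\mathsf e=\frac12(c^{-2}v_t^2+|\nabla v|^2)$ we have
$$
\mathsf E_{m_c}=\int\big(X^0\mathsf e+c^{-2}v_t(Yv+\kappa v)\big)dx.
$$
A computation gives $\kappa_0^2+Y\kappa_0=\frac12\ja r^{-4}+\frac74\ja r^{-6}$. Hence
$$
\|Yv+\kappa_0v\|^2=\|Yv\|^2-\int(\kappa_0^2+Y\kappa_0)v^2dx\le\|\nabla v\|^2,
$$
and $\|Yv+\kappa v\|\le(1+2\theta)\|\nabla v\|$ by Hardy's inequality. Therefore
$$
\mathsf E_{m_c}\ge\Big(a_0-\frac{1+2\theta}c\Big)\int\mathsf e\,dx.
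$$
Since $a_0c>1$, we have $\mathsf E_G\sim\|\pa v\|^2$ for small $\theta$ and $\epsilon$.

\emph{The flat bulk term is positive.} A field $w(r-b(t))\pa_t$ contributes
$$
w'\,(\dot b\,\mathsf e+v_tv_r)=w'\Big(\frac c2|\pab v|^2+(\dot b-c)\,\mathsf e\Big)
$$
to $\mathsf B_{m_c}$. The pair $Y,\kappa$ contributes to $\int\mathsf B_{m_c}$ the integral of
$$
\pa_iY^j\pa_iv\pa_jv+\theta\ja r^{-5}(c^{-2}v_t^2-|\nabla v|^2)-\frac12(\Delta\kappa)v^2.
$$
The matrix $\pa_iY^j$ is at least $\ja r^{-3}$, while $\Delta\kappa_0=-\frac{15}2\ja r^{-7}$ and $|\Delta\ja r^{-5}|\les\ja r^{-7}$. Write $|v|_1^2=|\pa v|^2+\ja r^{-2}v^2$. For small $\theta$ we conclude that $\int\mathsf B_{m_c}\gtrsim\int\mathsf D$, where
$$
\mathsf D=w_1'|\pab v|^2+\big((1+t)^{-3/4}w_1'+w_2'\big)|\pa v|^2+\ja r^{-5}|v|_1^2.
$$

\emph{The error terms.} We claim that
\begin{equation}\label{err}
|\mathsf B_G-\mathsf B_{m_c}|+|(XH^{\mu\nu})\pa_\mu v\pa_\nu v|\les\epsilon\big(\mathsf D+(1+t)^{-9/8}|v|_1^2\big).
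\end{equation}
By Young's inequality and $\sigma\le1/12$,
\begin{equation}\label{young}
\rho^{-1+\sigma}\ja r^{-1}\le\ja r^{-5}+\rho^{-9/8}.
\end{equation}
The first term in \eqref{err} is bounded by $C|H|\big((w_1'+w_2')|\pa v|^2+\ja r^{-1}|v|_1^2\big)$. It is admissible by \eqref{H1} and \eqref{young}. For the second term we consider three regions.

Outside $\cK\cup\cK'$ we have $d^{-1}\les\ja r^{-1}+(1+t)^{-1}$, and \eqref{young} applies again.

In $\cK$ we substitute $\pa_\mu=\pab_\mu-c^{-1}\ho_\mu\pa_t$ and use \eqref{H1}, \eqref{H2}. The term is at most
$$
C\epsilon\rho^{-2+2\sigma}|\pa v|^2+C\epsilon\rho^{-1+\sigma}\ja{r-ct}^{-1}|\pab v||\pa v|.
$$
Since $\ja{r-ct}^{-2}\les(1+t)^{1/2}w_1'$, this is $\les\epsilon w_1'|\pab v|^2+\epsilon(1+t)^{-3/2+2\sigma}|\pa v|^2$.

It remains to consider $\cK'$ when $c\ne1$. There $d\sim\ja{r-t}$. If $c<1$, then
$$
|XH|\les\epsilon\rho^{-1+\sigma}\ja{r-t}^{-1}\les\epsilon(w_2'+\rho^{-2+2\sigma}).
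$$
If $c>1$, then $w_1\les1/\rho$ in $\cK'$. So the coefficients of
$$
X-t^{-1}S=w_1\pa_t+(\ja r^{-1}-t^{-1})\,x\cdot\nabla
$$
are $O(\ja{r-t}/\rho)$, and \eqref{H1} gives $|XH|\les\epsilon\rho^{-2+\sigma}$. This proves \eqref{err}.

For small $\epsilon$, \eqref{ident}, \eqref{err} and Hardy's inequality give
$$
\frac d{dt}\mathsf E_G\les(1+t)^{-9/8}\mathsf E_G+\|P_Gv\|\,\mathsf E_G^{1/2},
$$
and the proposition follows from Gronwall's lemma.
\end{proof}

\section{Estimates for the inhomogeneous terms}

The function $u=\phi-\psi$ has zero Cauchy data. Put
$$
A^{\mu\nu}=A_0^{\mu\nu}(h)+B^{\lambda\mu\nu}\pa_\lambda\psi,\qquad
Q(v,w)=B^{\lambda\mu\nu}\pa_\lambda v\,\pa_\mu\pa_\nu w.
$$
Then \eqref{fol} becomes
\begin{equation}\label{ueq}
\Box_cu+\pa_\mu\cN_2^\mu(U)+P_Au+Q(u,u)+\pa_\mu\cN_3^\mu(h,\pa\phi)=0.
\end{equation}
The tensor \eqref{G} is $G=m_c+H$, with
$$
H^{\mu\nu}=A^{\mu\nu}+B^{\lambda\mu\nu}\pa_\lambda u+H_2^{\mu\nu},\qquad H_2^{\mu\nu}=\pa\cN_3^\mu/\pa p_\nu.
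$$
Apply $\hat\Gamma^I$ to \eqref{ueq}. By the symmetry of $B$ we obtain $-P_G\Gamma^Iu=R_1+R_2+R_3+R_4$, where
\begin{align*}
R_1&=\hat\Gamma^I\pa_\mu\cN_2^\mu(U),&
R_3&=\hat\Gamma^IQ(u,u)-Q(u,\Gamma^Iu)-Q(\Gamma^Iu,u),\\
R_2&=\hat\Gamma^IP_Au-P_A\Gamma^Iu,&
R_4&=\hat\Gamma^I\pa_\mu\cN_3^\mu-P_{H_2}\Gamma^Iu.
\end{align*}
Throughout this section we assume that
\begin{equation}\label{boot}
\cX(t)\le\ve(1+t)^\sigma,\qquad0\le t\le t_*.
\end{equation}
Then Proposition \ref{lin} and \eqref{S2} give
\begin{equation}\label{pt}
|\pa\Gamma^I\phi|+|\pa\Gamma^Iu|+d\big(|\pa^2\Gamma^I\phi|+|\pa^2\Gamma^Iu|\big)\les\ve\rho^{-1+\sigma},\qquad|I|\le6.
\end{equation}

\begin{lemma}\label{good}
In $\cK$ we have $|(\pa A^{\mu\nu})\ho_\mu\ho_\nu|\les\ve\rho^{-2+4\delta}$. The tensor $H$ satisfies \eqref{H1} and \eqref{H2} with $\epsilon=C\ve$.
\end{lemma}
\begin{proof}
By Lemma \ref{null}, $|B^{\lambda\mu\nu}\ho_\mu\ho_\nu\pa_\lambda\pa v|\les|\pab\pa v|$. By \eqref{tan}, in $\cK$ this is $O(\ve\rho^{-2+4\delta})$ for $v=\psi$ and $O(\ve\rho^{-2+\sigma})$ for $v=u$.

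If $c\ne1$ then $|\pa h|\les\ve\rho^{-2+\delta}$ in $\cK$ by \eqref{h1}. If $c=1$ we use the wave coordinate condition as in \cite{LR1}. Namely, \eqref{tan} and \eqref{h1} give $|\pab h|\les\ve\rho^{-2+\delta}$ in $\cK$, and so by \eqref{h2}
$$
|\ho_\mu\pa A_0^{\mu\nu}|\les|\pa_\mu A_0^{\mu\nu}|+|\pab h|\les\ve\rho^{-2+2\delta}.
$$
Finally $|\pa H_2|\les\ve^2\rho^{-2+2\sigma}$. This proves the first claim and \eqref{H2}. The bound \eqref{H1} follows from \eqref{h1} and \eqref{pt}.
\end{proof}

\begin{lemma}\label{nf}
If $|J|,|K|\le9$ and $|J|+|K|\le10$, then $\|Q(\Gamma^Ju,\Gamma^Ku)\|\les(1+t)^{-3/2}\cX^2$.
\end{lemma}
\begin{proof}
Let $v=\Gamma^Ju$ and $w=\Gamma^Ku$. One of $|J|,|K|$ is at most $5$.

Outside $\cK$ we have $q\sim1+t$. If $|J|\le5$, then $|\pa v|\les\cX/\rho$, and the $L^2$ norm of $\pa^2w$ over this region is $O(\cX/(1+t))$. If $|K|\le5$, then $|\pa v||\pa^2w|\les(1+t)^{-2}\cX\,r^{-1}q|\pa v|$, and we use \eqref{S1}. In both cases we get $(1+t)^{-2}\cX^2$.

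In $\cK$, Lemma \ref{null} gives $|Q(v,w)|\les|\pab v||\pa^2w|+|\pa v||\pab\pa w|$. So by \eqref{tan}
$$
t|Q(v,w)|\les\sum_{|I|=1}|\Gamma^Iv||\pa^2w|+|\pa v|\big(q|\pa^2w|+|\pa\Gamma^{\le1}w|\big).
$$
In the last product the factor of lower order is $O(\cX/t)$ by \eqref{S2}, and the other is $O(\cX)$ in $L^2$. In the first product, if $|J|\le5$, we use $|\Gamma v|\les t^{-1/2}\cX$. If $|K|\le5$, we use $|\pa^2w|\les\cX r^{-1}\ja{r-ct}^{-1}$ and \eqref{S1} to get
$$
\int_{\cK}|\Gamma v|^2|\pa^2w|^2dx\les\cX^2\int_{|r-ct|\le\vartheta t}\|\Gamma v(t,r\,\cdot)\|^2_{L^2(S^2)}\frac{dr}{\ja{r-ct}^2}\les t^{-1}\cX^4.\qedhere
$$
\end{proof}

Let $[I]$ be the length of $I$ with each $\Omega$ and each $S$ counted twice. Put
$$
\cE_n=\sum_{|I|\le10,\ [I]\le n}\|\pa\Gamma^Iu\|,
$$
so that $\cE_{-1}=0$ and $\cE_{20}=E$.

\begin{prop}\label{inh}
Under the assumption \eqref{boot},
\begin{align}
\|P_G\Gamma^Iu\|&\les\ve^2(1+t)^{-1+8\delta}+\ve(1+t)^{-1+4\delta}\cE_{[I]-1},&&|I|\le10,\label{I1}\\
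\|\Box_c\Gamma^Iu\|&\les\ve^2(1+t)^{-1+8\delta}+\ve(1+t)^{-1+4\delta}E,&&|I|\le9.\label{I2}
\end{align}
\end{prop}
\begin{proof}
\emph{The term $R_1$.} By Proposition \ref{lin}, $|R_1|\les\ve^2\rho^{-2+8\delta}d^{-1}$. Since
$$
d^{-2}\le\ja r^{-2}+\ja{r-t}^{-2}+\ja{r-ct}^{-2}+(1+t)^{-2},
$$
we get $\|R_1\|\les\ve^2(1+t)^{-1+8\delta}$.

\emph{The term $R_2$.} We have $\hat\Gamma P_Av=P_A\Gamma v+P_{A_\Gamma}v$. Here $A_\Gamma=\Gamma A$ for a translation, and otherwise $A_\Gamma-\Gamma A$ is a constant linear combination of the components of $A$. Hence $R_2$ is a sum of terms
$$
(\pa_\mu A_J^{\mu\nu})\pa_\nu\Gamma^Ku+A_J^{\mu\nu}\pa_\mu\pa_\nu\Gamma^Ku,\qquad[J]+[K]=[I],\quad|K|<|I|,\quad [J]\ge1,
$$
with $|A_J|+|\pa A_J|\les\ve\rho^{-1+4\delta}$. The first summand is bounded in $L^2$ by the last term of \eqref{I1}. So is the second if $[J]\ge2$, because then $1+[K]\le[I]-1$.

If $[J]=1$ the second summand is $(\pa A^{\mu\nu})\pa_\mu\pa_\nu v$ with $v=\Gamma^Ku$ and $|K|\le9$. Outside $\cK$ it is at most $C\ve(1+t)^{-2+4\delta}q|\pa^2v|$. In $\cK$ we write $\pa_\mu\pa_\nu v=c^{-2}\ho_\mu\ho_\nu v_{tt}+O(|\pab\pa v|)$. Lemma \ref{good} and \eqref{tan} then bound it by
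$$
C\ve(1+t)^{-2+4\delta}\big(q|\pa^2v|+|\pa\Gamma^{\le1}v|\big).
$$
So its norm is $\les\ve(1+t)^{-2+4\delta}\cX\les\ve^2(1+t)^{-1}$.

\emph{The term $R_3$.} Since $B$ is invariant under rotations, $\Gamma Q(v,w)-Q(\Gamma v,w)-Q(v,\Gamma w)$ is a constant multiple of $Q(v,w)$. Thus $R_3$ is a linear combination of the terms in Lemma \ref{nf}, and $\|R_3\|\les\ve^2(1+t)^{-3/2+2\sigma}\les\ve^2(1+t)^{-1}$.

\emph{The term $R_4$.} The terms with $|I|+2$ derivatives on $u$ cancel. By the chain rule, what remains is a sum of bounded functions times products of at least three factors. The factors are of the form $\Gamma^JU$, $\pa\Gamma^JU$ or $\pa\Gamma^Ju$ with $|J|\le10$, and the $|J|$ add up to at most $11$. So at most one factor is $\pa\Gamma^Ju$ with $|J|>6$. All the others are $O(\ve\rho^{-1+\sigma})$. Therefore
$$
\|R_4\|\les\ve^2(1+t)^{-2+2\sigma}E+\ve^3\|\rho^{-3+3\sigma}\|\les\ve^3(1+t)^{-5/4}.
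$$
This proves \eqref{I1}.

For \eqref{I2} apply $\hat\Gamma^I$ to \eqref{ueq}. Since $|I|\le9$, we have $\|\hat\Gamma^IP_Au\|\les\ve(1+t)^{-1+4\delta}E$ directly. The other three terms are estimated as $R_1$, $R_3$ and $R_4$, and no cancellation is needed.
\end{proof}

\section{Global existence of the foliation}\label{sec:fol}

\begin{theorem}\label{folthm}
For small $\ve$, equation \eqref{fol} has a smooth solution on $\R^{1+3}_+$ with data $(0,\phi_1)$, and $|\pa\Gamma^I\phi|\les\ve\rho^{-1+\sigma}$ for $|I|\le6$.
\end{theorem}
\begin{proof}
A smooth local solution exists, and it can be continued as long as $\pa\phi$ stays small and $\pa^2\phi$ stays bounded, see \cite[Chapter 6]{Ho}. At $t=0$ we have $u=\pa_tu=0$ and $|\pa^kU|\les\ve\ja r^{-1+\delta-k}$. So \eqref{ueq} gives inductively $|\pa^ku|\les\ve^2\ja r^{-1+2\delta-k}$ for $k\le11$. Hence $\cX(0)\les\ve^2$.

Suppose that \eqref{boot} holds on $[0,t_*]$. By Lemma \ref{good} we may apply Proposition \ref{energy} to $\Gamma^Iu$. With \eqref{I1} this gives
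$$
\cE_n(t)\les\ve^2(1+t)^{8\delta}+\ve\int_0^t(1+\tau)^{-1+4\delta}\cE_{n-1}(\tau)\,d\tau.
$$
By induction $\cE_n\les\ve^2(1+t)^{(8+4n)\delta}$, and so $E\les\ve^2(1+t)^{88\delta}$. Now \eqref{KS3} and \eqref{I2} give
$$
\cX(t)\les\ve^2(1+t)^{92\delta}\le\ve^2(1+t)^\sigma.
$$
For small $\ve$ this improves \eqref{boot}. By continuity the solution is global and obeys \eqref{pt}. We remove the cutoff as explained in Section \ref{sec:eq}.
\end{proof}

In particular $\pa_tT=1+O(\ve)$, so $(t,x)\mapsto(T,x)$ is a diffeomorphism of $\R^{1+3}_+$ and $T\sim t$. The level sets of $T$ are space-like. The components of $g$ in the coordinates $(T,x)$ are smooth functions of $(h,\pa\phi)$. With derivatives now taken in these coordinates, we obtain
\begin{equation}\label{bg}
|\pa^k(\alpha-1)|+|\pa^k\bar\beta|+|\pa^k(\bar\gamma_{ab}-\delta_{ab})|\les\ve(1+T)^{-1+\sigma},\qquad k\le5.
\end{equation}

\section{Global existence of the spatial coordinates}

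We now solve \eqref{xieq} with the data $\xi=0$, $D\xi=\bar\beta-\beta_0$. We use only \eqref{bg} and \eqref{gdata}. These bounds are stable under multiplication by $\chi(r/R)$, so as before we may assume compact support in $x$.

\subsection{The low frequencies}
Let $\mathcal L=\mu_0(\Delta+\frac13\nabla\operatorname{div})$. Let $\Pi_\Lambda$ be a smooth cutoff to frequencies $|k|\les\Lambda$, where $\Lambda\ge1$, so that $\|(1-\Pi_\Lambda)\varphi\|_\infty\les\Lambda^{-1}\|\nabla\varphi\|_\infty$.

\begin{lemma}\label{heat}
If $\zeta_{TT}+\eta\zeta_T=\mathcal L\zeta$ and $\zeta(0)=0$, then
$$
\|\nabla^j\Pi_\Lambda\zeta(T)\|_\infty\le C_\Lambda(1+T)^{-j/2}\|\zeta_T(0)\|_\infty,\qquad j=1,2.
$$
\end{lemma}
\begin{proof}
In this proof all constants may depend on $\Lambda$. Let
$$
\Phi(T,z)=\frac{e^{\lambda_+T}-e^{\lambda_-T}}{\lambda_+-\lambda_-},\qquad\lambda_\pm=-\frac\eta2\pm\sqrt{\frac{\eta^2}4-z}.
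$$
This is an entire function of $z$. For $z$ in a bounded subset of $[0,\infty)$ there is $b>0$ with
$$
|\pa_z^n\Phi|\les(1+T)^ne^{-bzT},\qquad n\le2.
$$
For small $z$ this follows from $\lambda_\pm\le-z/\eta$. For the other $z$ it follows from Cauchy's estimates, since $\operatorname{Re}\lambda_\pm$ is then bounded above by a negative constant.

The solution operator has the symbol $\Phi(T,\mu_0|k|^2)(1-\pi_k)+\Phi(T,\frac43\mu_0|k|^2)\pi_k$, where $\pi_k$ is the projection onto $k$. So the symbol $\mathsf m$ of the operator in the lemma obeys
$$
|\nabla_k^n\mathsf m|\les|k|^{j-n}e^{-b'(1+T)|k|^2},\qquad n\le2,
$$
for some $b'>0$. Since $j\ge1$, we get $\|\nabla_k^n\mathsf m\|_{L^2}\les(1+T)^{(n-j)/2-3/4}$. The $L^1$ norm of the kernel is at most $C\|\mathsf m\|_{L^2}^{1/4}\|\nabla^2\mathsf m\|_{L^2}^{3/4}\les(1+T)^{-j/2}$.
\end{proof}

\subsection{The nonlinear problem}
Let $\|\cdot\|_s$ be the supremum of the $H^s$ norms over all unit balls. Put $v=D\xi$ and $\mathcal Y=\|v\|_4+\|\nabla^2\xi\|_3$.

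\begin{theorem}\label{shiftthm}
For small $\ve$, equation \eqref{xieq} has a global smooth solution, and
\begin{equation}\label{xidec}
\|\nabla\xi\|_\infty\les\ve(1+T)^{-1/2+2\sigma},\qquad\mathcal Y\les\ve(1+T)^{-1+2\sigma}.
\end{equation}
\end{theorem}
\begin{proof}
The system is symmetric hyperbolic. It has a smooth local solution, which continues as long as $\nabla\xi$ is small and $(\nabla\xi,v)$ is bounded in $C^1$, see \cite{Ka}. So it suffices to prove \eqref{xidec} on any interval $[0,T_*]$ on which
\begin{equation}\label{boot2}
(1+T)^{1/4}\|\nabla\xi\|_\infty+(1+T)^{3/4}\mathcal Y\le\ve^{2/3}.
\end{equation}
Indeed \eqref{boot2} holds initially, and \eqref{xidec} improves it. Put $\mathsf s=\ve(1+T)^{-1+\sigma}$. By \eqref{bg} and \eqref{boot2},
\begin{equation}\label{prod}
\|F\|_4+(\|\nabla\xi\|_\infty+\mathcal Y)\,\mathcal Y\les\mathsf s.
\end{equation}

\emph{The $L^\infty$ estimate.} We have $\xi_T=v+\bar\beta\cdot\nabla\xi$. So $D\xi-\xi_T$ and $D^2\xi-\xi_{TT}$ are $O(\mathsf s)$. The coefficients $\tilde\gamma^{-1}L^{ab}$ differ from those of $\mathcal L$ by $O(|\nabla\xi|+\mathsf s)$. Hence
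$$
\|\xi_{TT}+\eta\xi_T-\mathcal L\xi\|_\infty\les\mathsf s,
$$
and Lemma \ref{heat} with Duhamel's formula gives
\begin{equation}\label{low}
\|\nabla^j\Pi_\Lambda\xi\|_\infty\le C_\Lambda\ve(1+T)^{-j/2+2\sigma},\qquad j=1,2.
\end{equation}

\emph{The energy estimate.} For $2\le|I|\le4$ put $u=\nabla^I\xi$ and $p=\nabla^Iv$. Then
$$
Du=p+F_1,\qquad Dp+\eta p=\tilde\gamma^{-1}L^{ab}\pa_a\pa_bu+F_2,
$$
where $F_1=[D,\nabla^I]\xi$ and $F_2=[D,\nabla^I]v+[\nabla^I,\tilde\gamma^{-1}L^{ab}]\pa_a\pa_b\xi+\nabla^IF$. We have $\|\nabla(\tilde\gamma^{-1}L)\|_3\les\mathcal Y+\mathsf s$, and $H^3$ is an algebra. So \eqref{bg} and \eqref{prod} give $\|F_1\|_1+\|F_2\|_0\les\mathsf s$. Define
$$
e_I=\frac12\tilde\gamma(p,p)+\frac12L^{ab}\pa_bu\cdot\pa_au+\frac\eta2\tilde\gamma(p,u)+\frac{\eta^2}4\tilde\gamma(u,u).
$$
Then $e_I\sim|p|^2+|\nabla u|^2+|u|^2$. The quantities $D\tilde\gamma$, $DL$, $\nabla L$, $\bar\beta$ and $\nabla\bar\beta$ are $O(\ve^{2/3})$. So the equations give
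\begin{multline*}
De_I+\frac\eta2\big(\tilde\gamma(p,p)+L^{ab}\pa_bu\cdot\pa_au\big)=\pa_a\Big(L^{ab}\pa_bu\cdot\big(p+\frac\eta2u\big)\Big)\\
+O\big(\ve^{2/3}e_I+(|F_1|+|\nabla F_1|+|F_2|)\,e_I^{1/2}\big).
\end{multline*}
Multiply by $\exp(-\theta\ja{x-x_0})$, integrate, and sum over $I$. Let $\mathcal H(T,x_0)$ be the resulting weighted integral of $\sum e_I$. The derivatives of the weight produce $O(\theta\mathcal H)$. The dissipation controls every term of $\sum e_I$ except $|\nabla^2\xi|^2$. Hence, fixing $\theta$ small and then taking $\ve$ small, we find $b>0$ with
$$
\pa_T\mathcal H+b\mathcal H\les\|\nabla^2\xi\|_\infty^2+\mathsf s^2,\qquad\mathcal H(0,x_0)\les\ve^2.
$$

\emph{Conclusion.} Let $\mathcal H_*$ be the supremum of $(1+T)^{1-2\sigma}\mathcal H^{1/2}$ over all $x_0$ and $T\le T_*$. It is finite. By Sobolev's inequality $\|\nabla^3\xi\|_\infty\les\sup_{x_0}\mathcal H^{1/2}$. The last estimate and \eqref{low} therefore give
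$$
\mathcal H_*\le C\ve+C\sup_{T\le T_*}(1+T)^{1-2\sigma}\|\nabla^2\xi\|_\infty\le C_\Lambda'\ve+C'\Lambda^{-1}\mathcal H_*,
$$
with $C'$ independent of $\Lambda$. Fixing $\Lambda$ large we obtain $\mathcal H_*\les\ve$. This bounds $\|\nabla^2\xi\|_3$ and $\|\nabla^2v\|_2$.

Next, $Dv+\eta v=O(\ve(1+T)^{-1+2\sigma})$. Integration along the flow of $D$ bounds $\|v\|_\infty$ by the same quantity, and $\nabla v$ is bounded by interpolation. Finally $\|\nabla\xi\|_\infty\les\|\nabla\Pi_\Lambda\xi\|_\infty+\|\nabla^2\xi\|_\infty$. This proves \eqref{xidec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T$ from Theorem \ref{folthm} and $y=x+\xi$ from Theorem \ref{shiftthm}. Since $\|\nabla\xi\|_\infty\les\ve$, the map $x\mapsto y$ is a diffeomorphism of $\R^3$ for each $T$. By Section \ref{sec:eq} the gauge conditions hold. We have
$$
\beta=\bar\beta-v,\qquad|\tilde\Gamma|\les|\nabla^2\xi|+|\nabla\bar\gamma|,\qquad
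|\gamma_{ij}-\delta_{ij}|\les|\nabla\xi|+|\bar\gamma_{ab}-\delta_{ab}|.
$$
The second fundamental form is a tensor, and it is bounded by $|\pa\bar\gamma|+|\nabla\bar\beta|$. So \eqref{dec1} and \eqref{dec2} follow from \eqref{bg} and \eqref{xidec}. Any other solution satisfies \eqref{fol} and then \eqref{xieq} with the same Cauchy data. It coincides with ours by local uniqueness, applied in backward cones.
\end{proof}

\section{Formation of gauge shocks}\label{sec:shock}

In spherical symmetry both parts of Theorem \ref{shock} reduce to a system
\begin{equation}\label{rad}
(\pa_t+\lambda_+\pa_r)w=r^{-1}N_+,\qquad(\pa_t+\lambda_-\pa_r)z=r^{-1}N_-,\qquad r>0,
\end{equation}
for a scalar $w$ and a vector $z$. Here $\lambda_\pm$ and $N_\pm$ are smooth functions of $(w,z)$ near $0$, and for some $c>0$
\begin{equation}\label{struct}
\lambda_\pm(0)=\pm c,\qquad N_\pm(0)=0,\qquad\pa_wN_+(0)=-c,\qquad k:=\pa_w\lambda_+(0)\ne0.
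\end{equation}

\begin{lemma}\label{blow}
Let $C_0\ge1$. If $R$ is large, then the following holds for all sufficiently small $\epsilon$ with $k\epsilon>0$. No solution of \eqref{rad} whose data satisfy
$$
w=z=0\ \text{ for }r\ge R+1,\qquad|w|+|z|\le C_0|\epsilon|,\qquad w(0,R)=\epsilon+O(\epsilon^2)
$$
is smooth for all $t\ge0$.
\end{lemma}
\begin{proof}
Suppose there is such a solution, and put $l=R+ct$. By uniqueness it vanishes for $r\ge l+1$, so $r=l+1$ is an outgoing characteristic. The outgoing characteristic $r_0(t)$ starting at $r=R$ therefore satisfies $r_0<l+1$. Assume that, up to some time,
\begin{equation}\label{boot3}
r_0\ge l-1,\qquad|w|+|z|\le4C_0|\epsilon|R/l\quad\text{in the strip }r_0\le r\le l+1.
\end{equation}
This holds initially. We take $|\epsilon|R\le1$, and $C$ will denote constants independent of $R$ and $\epsilon$.

An incoming characteristic, followed backwards from a point of the strip, reaches $r=l+1$ or $t=0$ within time $2/c$. Hence in the strip
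$$
|z|\le C|\epsilon|R/l^2+C_0|\epsilon|\,\mathbf 1_{\{ct\le2\}}.
$$
So the integral of $|z|+w^2$ along any outgoing characteristic in the strip is at most $C|\epsilon|$. On such a characteristic \eqref{struct} gives
$$
\frac d{dt}(rw)=\lambda_+w+N_+=O(|z|+w^2).
$$
Thus $rw$ differs from its initial value by at most $C|\epsilon|$. For large $R$ it follows that $|w|+|z|\le3C_0|\epsilon|R/l$ in the strip, and that $kw\ge k\epsilon R/(2l)$ on $r=r_0$. Since $\dot r_0=c+kw+O(|z|+w^2)$, we get
$$
r_0-l\ge\frac{k\epsilon R}{2c}\log\frac lR-C|\epsilon|.
$$
Both inequalities in \eqref{boot3} are improved, so they hold for all $t$. But then $r_0-l\to\infty$, which contradicts $r_0<l+1$.
\end{proof}

The proof uses the equations only in the strip, where the solution remains small. The obstruction is the crossing of two outgoing characteristics.

\begin{proof}[Proof of Theorem \ref{shock}]
Fix $\varphi_0\in C_0^\infty(-1,1)$ with $\varphi_0(0)=1$.

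(1) For $h=0$ and radial $\phi$, equation \eqref{fol} is
$$
G^{00}\phi_{tt}+2G^{0r}\phi_{tr}+G^{rr}\phi_{rr}+2W\phi_r/r=0.
$$
Near $0$ this is a strictly hyperbolic $2\times2$ system for $(\phi_t,\phi_r)$. It has Riemann invariants $w$ and $z$ which equal $\phi_t-c\phi_r$ and $\phi_t+c\phi_r$ to first order. In these variables it takes the form \eqref{rad}, and the linear part of $N_+$ is $2c^2\phi_r=c(z-w)$.

On $z=0$ we have $\pa\phi=-w\ho/(2c)+O(w^2)$. The speed $\lambda_+$ is determined by $G^{\mu\nu}\zeta_\mu\zeta_\nu=0$ with $\zeta=(-\lambda_+,\omega)$. Differentiating in $w$ and using Lemma \ref{null} we find
$$
k=-\frac14B^{\lambda\mu\nu}\ho_\lambda\ho_\mu\ho_\nu=-\frac{f'(1)+2f(1)-2}{4c}\ne0.
$$
Lemma \ref{blow} applies with $\phi_1=\epsilon\varphi_0(r-R)$ and $\epsilon=\ve\operatorname{sgn}k$.

(2) Let $y=(r+u)\omega$ and $\zeta=u/r$. Then $\Theta=(1+u_r)(1+\zeta)^2$, and \eqref{yeq} with $\eta=0$ is
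$$
u_{tt}=\lambda^2u_{rr}+\mu_0\Theta^{-2/3}\Big(2+\frac{2(1+u_r)}{3(1+\zeta)}\Big)\frac{u_r-\zeta}r,
$$
where $\lambda(u_r,\zeta)=c\,(1+u_r)^{-1/3}(1+\zeta)^{-2/3}$ and now $c^2=4\mu_0/3$. We also have $\zeta_t=u_t/r$ and $\zeta_r=(u_r-\zeta)/r$. Put
$$
w=u_t-\int_0^{u_r}\lambda(s,\zeta)\,ds,\qquad
z=(z_1,z_2)=\Big(u_t+\int_0^{u_r}\lambda(s,\zeta)\,ds,\ \zeta\Big).
$$
These satisfy \eqref{rad} with $\lambda_\pm=\pm\lambda$. To first order $u_r=(z_1-w)/(2c)$ and $N_+=2c^2(u_r-\zeta)$. So \eqref{struct} holds with $k=1/6$. Lemma \ref{blow} applies with $u=0$ and $u_t=\ve\varphi_0(r-R)$ at $t=0$, that is, with $\beta_0=-\ve\varphi_0(r-R)\omega$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al1} M. Alcubierre, \emph{Appearance of coordinate shocks in hyperbolic formalisms of general relativity}, Phys. Rev. D 55 (1997), 5981.
\bibitem{Al2} M. Alcubierre, \emph{Hyperbolic slicings of spacetime: singularity avoidance and gauge shocks}, Class. Quantum Grav. 20 (2003), 607.
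\bibitem{ABD} M. Alcubierre, B. Br\"ugmann, P. Diener, M. Koppitz, D. Pollney, E. Seidel and R. Takahashi, Phys. Rev. D 67 (2003), 084023.
\bibitem{A} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.
\bibitem{BCC} J. Baker, J. Centrella, D.-I. Choi, M. Koppitz and J. van Meter, Phys. Rev. Lett. 96 (2006), 111102.
\bibitem{BH} T. Baumgarte and D. Hilditch, \emph{Shock-avoiding slicing conditions: tests and calibrations}, arXiv:2207.06376.
\bibitem{BS} T. Baumgarte and S. Shapiro, Phys. Rev. D 59 (1999), 024007.
\bibitem{BeS} H. Beyer and O. Sarbach, \emph{On the well posedness of the Baumgarte--Shapiro--Shibata--Nakamura formulation of Einstein's field equations}, Phys. Rev. D 70 (2004), 104004.
\bibitem{BM} C. Bona, J. Mass\'o, E. Seidel and J. Stela, Phys. Rev. Lett. 75 (1995), 600.
\bibitem{Br} D. Brown, \emph{BSSN revisited}, abstract C11.5, APS April Meeting, 2009.
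\bibitem{CLMZ} M. Campanelli, C. Lousto, P. Marronetti and Y. Zlochower, Phys. Rev. Lett. 96 (2006), 111101.
\bibitem{C1} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986), 267--282.
\bibitem{C2} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS, 2007.
\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton, 1993.
\bibitem{GGH} D. Garfinkle, C. Gundlach and D. Hilditch, \emph{Comments on Bona--Mass\'o type slicing conditions in long-term black hole evolutions}, arXiv:0707.0726.
\bibitem{GH} E. Gasper\'in and D. Hilditch, \emph{The weak null condition in free-evolution schemes for numerical relativity}, Class. Quantum Grav. 36 (2019), 195016.
\bibitem{GM} C. Gundlach and J. M. Mart\'in-Garc\'ia, \emph{Well-posedness of formulations of the Einstein equations with dynamical lapse and shift conditions}, Phys. Rev. D 74 (2006), 024016.
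\bibitem{HV} P. Hintz and A. Vasy, \emph{Stability of Minkowski space and polyhomogeneity of the metric}, Ann. PDE 6 (2020).
\bibitem{Ho} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.
\bibitem{J} F. John, \emph{Blow-up of radial solutions of $u_{tt}=c^2(u_t)\Delta u$ in three space dimensions}, Mat. Apl. Comput. 4 (1985), 3--18.
\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975), 181--205.
\bibitem{K} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23 (1986), 293--326.
\bibitem{KS} S. Klainerman and T. Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. 49 (1996), 307--321.
\bibitem{L1} H. Lindblad, \emph{On the lifespan of solutions of nonlinear wave equations with small initial data}, Comm. Pure Appl. Math. 43 (1990), 445--472.
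\bibitem{L2} H. Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J. Math. 130 (2008), 115--157.
\bibitem{LR1} H. Lindblad and I. Rodnianski, \emph{Global existence for the Einstein vacuum equations in wave coordinates}, Comm. Math. Phys. 256 (2005), 43--110.
\bibitem{LR2} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010), 1401--1477; arXiv:math/0411109.
\bibitem{LOW} J. Luk, S.-J. Oh and C. Warnick, \emph{Stability of the Minkowski spacetime in Newman--Unti gauge}, arXiv:2606.31090.
\bibitem{Ma} A. Matsumura, \emph{On the asymptotic behavior of solutions of semi-linear wave equations}, Publ. RIMS 12 (1976), 169--189.
\bibitem{Mo} C. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. A 306 (1968), 291--296.
\bibitem{SN} M. Shibata and T. Nakamura, Phys. Rev. D 52 (1995), 5428.
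\bibitem{Sp} J. Speck, \emph{Shock formation in small-data solutions to 3D quasilinear wave equations}, AMS, 2016.
\bibitem{vM} J. van Meter, J. Baker, M. Koppitz and D.-I. Choi, \emph{How to move a black hole without excision}, Phys. Rev. D 73 (2006), 124011.
\bibitem{WY} C. Wang and X. Yu, \emph{Global existence of null-form wave equations on small asymptotically Euclidean manifolds}, arXiv:1207.5218.
\bibitem{Y} S. Yang, \emph{On the quasilinear wave equations in time dependent inhomogeneous media}, arXiv:1312.7264.
\end{thebibliography}
\end{document}
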